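\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{exam}[thm]{Example}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\KSt}{K(\mathrm{St})}
\newcommand{\KVar}{K(\mathrm{Var})}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator*{\Av}{Av}

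\title{\bf Motivic classes of representation varieties\\ of surface groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a compact oriented surface with finitely many punctures, possibly
none, consider the variety of representations of its fundamental
group in $\GL_n(\bC)$ with prescribed conjugacy classes at the
punctures. We prove that its class in the Grothendieck ring of stacks
is a polynomial in the class of the affine line. In particular the
point counting formulas of T.~Hausel and F.~Rodriguez-Villegas for
closed surfaces are identities in this ring, in every rank and genus.
We also prove polynomiality for the multiplicative preprojective
algebra of an arbitrary quiver.
\end{abstract}

\section{Introduction}
The numbers of points of representation varieties of surface groups
over finite fields were computed in~\cite{HRV}, \cite{HLRV} from the
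character table of $\GL_n(\mathbb{F}_q)$, and they are polynomials in
$q$. This paper shows that these polynomials come from cut and paste
relations between complex varieties.

\subsection{Representation varieties}
Let $G=\GL_n(\bC)$, let $g,k\ge 0$, and let $C_1,\dots,C_k\subset G$
be conjugacy classes. The variety which we study is
\begin{align}\label{X}
X=\Bigl\{(A_i,B_i,Y_j)\in G^{2g}\times\prod_{j=1}^k C_j \Bigm|
\prod_{i=1}^g A_iB_iA_i^{-1}B_i^{-1}\prod_{j=1}^k Y_j=1\Bigr\}.
\end{align}
The quotient stack $[X/G]$ is the \textit{character stack} of a
surface of genus $g$ with $k$ punctures. For $\zeta\in\bC^{\ast}$ we
write $X_{g,n}^{\zeta}\subset G^{2g}$ for the variety on which the
product of the $g$ commutators is the scalar $\zeta$. Thus
$X_{g,n}^1=\Hom(\pi_1(\Sigma_g),G)$ for the closed surface $\Sigma_g$.

For $g\ge 1$ define $V_n(q),P_n(q)\in\bZ[q^{\pm1}]$ by
\begin{align*}
\Exp\Bigl(\sum_{n\ge1}V_n(q)T^n\Bigr)
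&=\sum_{\lambda}q^{(1-g)\langle\lambda,\lambda\rangle}
\prod_{s\in\lambda}(1-q^{h(s)})^{2g-2}\,T^{|\lambda|},\\
\sum_{n\ge0}P_n(q)T^n&=\Exp\Bigl((q-1)\sum_{n\ge1}V_n(q)T^n\Bigr).
\end{align*}
Here $\Exp$ is the plethystic exponential in $q$ and $T$, the sum is
over partitions, $h(s)$ is the hook length, and
$\langle\lambda,\lambda\rangle$ is the sum of the squares of the
column lengths. Hausel and
Rodriguez-Villegas~\cite[Section 3]{HRV} showed that
\begin{align}\label{count}
\frac{|X_{g,n}^{1}(\mathbb{F}_q)|}{|\GL_n(\mathbb{F}_q)|}
=q^{(g-1)n^2}P_n(q),\qquad
\frac{|X_{g,n}^{\zeta}(\mathbb{F}_q)|}{|\GL_n(\mathbb{F}_q)|}
=q^{(g-1)n^2}(q-1)V_n(q),
\end{align}
where $\zeta\in\mathbb{F}_q$ is a primitive $n$-th root of unity. By
Katz's appendix to~\cite{HRV}, the counting polynomials are the
Hodge--Deligne polynomials $E(\,\cdot\,;u,v)$ of the complex
varieties, with $q=uv$. Generic semisimple classes $C_j$ are treated
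in~\cite{HLRV}.

\subsection{Classes in the Grothendieck ring}
Let $\KVar$ be the Grothendieck ring of complex varieties and
$\bL=[\bA^1]$. The class $[X]/[G]$ of the character stack lies in the
Grothendieck ring of stacks with affine stabilizers, which
is~\cite{Ek}
$$\KSt=\KVar[\,\bL^{-1},(\bL^i-1)^{-1}:i\ge1\,].$$
A class in this ring carries more information than its Hodge--Deligne
polynomial. For instance it determines the integral cohomology groups
of a smooth projective variety~\cite{Ek}. So the class of an Enriques
surface is not a polynomial in $\bL$, although its Hodge--Deligne
polynomial is $1+10q+q^2$. Point counts therefore leave the following
question open.

\begin{prob}\label{problem}
Is $[X]\in\KSt$ a polynomial in $\bL$? In particular, do the formulas
(\ref{count}) hold in $\KSt$?
\end{prob}

The computation of such classes is the aim of the topological field
theories developed in~\cite{GLM}, \cite{HV}, \cite{GHV}. These have
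been evaluated for particular groups of small rank, one group at a
time. In arbitrary rank, Bryan and Morrison~\cite{BM} computed the
classes of commuting varieties, which is the case of the torus.
Mellit~\cite{Me} treated generic semisimple classes of which one has
$n$ distinct eigenvalues. He decomposed a vector bundle over the
character variety into products of tori and affine spaces, so that in
his case only $\bL$ has to be inverted. (See also Su~\cite{Su}.)
These decompositions start from the complete flag of eigenspaces at
the special puncture, and a closed surface has no such flag. To our
knowledge there has been no answer in general rank for closed
surfaces of genus $g\ge2$. Our main result answers
Problem~\ref{problem} in all cases.

\begin{thm}\label{main}{\bf [Theorem~\ref{surface}]}
For all $n$, $g$, $k$ and all conjugacy classes $C_1,\dots,C_k$, there
is $P\in\bZ[q]$ such that $E(X;u,v)=P(uv)$ and $[X]=P(\bL)$ in $\KSt$.
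\end{thm}

\begin{cor}\label{main2}{\bf [Corollary~\ref{formula}]}
For $g,n\ge1$ and a primitive $n$-th root of unity $\zeta$, we have
$$\frac{[X_{g,n}^{1}]}{[\GL_n]}=\bL^{(g-1)n^2}P_n(\bL),\qquad
\frac{[X_{g,n}^{\zeta}]}{[\GL_n]}=\bL^{(g-1)n^2}(\bL-1)V_n(\bL).$$
\end{cor}

No integer is inverted in these statements, and the classes $C_j$
need not be generic or semisimple.

\subsection{Reduction of the rank}
We do not use irreducible characters. Instead we work in the
convolution algebra of motivic functions on $\GL_n$ and argue by
induction on $n$. For this one needs a class of integrals which is
stable under the induction. It is generated by constant matrices and
by pairs $(x,x^{-1})$ of variable matrices, under multiplication,
evaluation at the identity and parabolic inflation. (See
Definition~\ref{admissible}.)

\begin{thm}\label{main3}{\bf [Theorem~\ref{reduction}]}
Every integral in this class belongs to the subring
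$\bZ[\,\bL^{\pm1},(\bL^i-1)^{-1}:i\ge1\,]$ of $\KSt$.
\end{thm}

The matrices of the largest size in such an integral are organized
into surfaces. In Section~\ref{open} we eliminate a surface which has
an invariant subspace along some boundary circle. We do this by
following the position of a fixed subspace, an idea which goes back
to Deodhar~\cite{De} and is applied to complete flags in~\cite{Me}.
In Section~\ref{closed} we treat closed surfaces. There the main point
is that the proof of the Gelfand--Graev multiplicity one
theorem~\cite{GG} is valid for motivic functions. It implies that once
a surface has one puncture of Gelfand--Graev type, each handle can be
replaced by two more.

In Section~\ref{compare} we deduce Theorem~\ref{main}. The same
argument applies to certain varieties of Stokes data, and it gives the
following.

\begin{thm}\label{main4}{\bf [Theorem~\ref{quiver}]}
For every finite quiver, dimension vector and parameter, the class in
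$\KSt$ of the representation variety of the multiplicative
preprojective algebra is a polynomial in $\bL$.
\end{thm}

\subsection*{Convention}
Vector spaces are finite dimensional. Vector spaces, subspaces and
flags are defined over $\bC$, and a \textit{constant} is a
$\bC$-valued point of a group. A \textit{point} may have values in any
field $K\supset\bC$. We put
$$\Lambda=\bZ[\,\bL^{\pm1},(\bL^i-1)^{-1}:i\ge1\,]\subset\KSt.$$

\section{Generalities on motivic group algebras}
This section sets up the calculus which replaces summation over a
finite group.

\subsection{Motivic functions}
We use Grothendieck rings with exponentials, for which we refer
to~\cite{CL} and~\cite[Section 1.1]{CLL}. Let $S$ be a scheme of
finite type over a field $K\supset\bC$. Consider the group generated
by isomorphism classes of pairs $[Y,f]$, where $Y$ is an $S$-scheme of
finite type and $f\colon Y\to\bA^1$ is a morphism, modulo the scissor
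relations and the relations $[Y\times\bA^1,\mathrm{pr}_2]=0$. It is a
ring under $[Y,f][Y',f']=[Y\times_SY',f+f']$. Let $\cM(S)$ be its
localization at $\bL$ and all $\bL^i-1$.

We regard elements of $\cM(S)$ as functions on $S$. Values at points
are given by pull-back, and push-forward is written as an integral.
Fubini's theorem, base change and the projection formula hold by
definition. We put $\psi(f)=[S,f]$, so that
$\psi(f+f')=\psi(f)\psi(f')$. We will use the following facts.
\begin{itemize}
\item A function which vanishes at every point is zero. Indeed a
relation at a generic point spreads out, and one concludes by
noetherian induction. Hence an identity depending on parameters can be
checked for each point of the parameter space, and then integrated.
\item For a linear form $\ell$ on $\bA^m_K$, the integral
$\int_{\bA^m}\psi(\ell)$ is $\bL^m$ if $\ell=0$ and is $0$ otherwise.
\item The map $\KSt\to\cM(\mathrm{pt})$, $[Y]\mapsto[Y,0]$, is
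injective. A left inverse is $[Y,f]\mapsto[f^{-1}(0)]-[f^{-1}(1)]$.
\end{itemize}

If $[S]$ is a unit of $\Lambda$, we write
$\Av_{s\in S}=[S]^{-1}\int_S$. Call an algebraic group
\textit{elementary} if it is an extension of a product of general
linear groups by a unipotent group. The unit group of a finite
dimensional $\bC$-algebra is elementary. Torsors under an elementary
group are Zariski locally trivial, and the class of the group is a
unit of $\Lambda$. So if an elementary group $H$ has an orbit
$O=H\cdot o$ with elementary stabilizer, then $[O]$ is a unit of
$\Lambda$ and
\begin{align}\label{orbit}
\int_O\varphi=[O]\,\Av_{h\in H}\varphi(h\cdot o),
\qquad\varphi\in\cM(O).
\end{align}

\subsection{Convolution}
Let $\Gamma$ be a product of general linear groups. From now on the
product in $\cM(\Gamma)$ is convolution, and $\otimes$ is the external
product. We identify a point of $\Gamma$ with its characteristic
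function. Then $a=\int_{x\in\Gamma}a(x)\,x$ for $a\in\cM(\Gamma)$, so
multilinear identities can be checked on points. Put $\tr(a)=a(1)$. We
have $\tr(ab)=\tr(ba)$ and
\begin{align}\label{inversion}
a=[\Gamma]\,\Av_{x\in\Gamma}\tr(x^{-1}a)\,x.
\end{align}
Define
$$z(a)=\Av_{x\in\Gamma}xax^{-1},\qquad
\kappa=\Av_{x,y\in\Gamma}xyx^{-1}y^{-1}.$$
These elements are invariant under conjugation, hence central. We have
$z(ab)=z(ba)$ and $\tr z(a)=\tr a$, and $z(ca)=c\,z(a)$ whenever $c$
is invariant under conjugation. The next lemma is the motivic form of
the usual rules for gluing surfaces in a Frobenius algebra.

\begin{lem}\label{gluing}
For $a,b\in\cM(\Gamma)$ we have
\begin{align}
\label{g1}\Av_x z(xax^{-1}b)&=z(a)z(b),\\
\label{g2}\Av_x z(xa)z(x^{-1}b)&=\kappa\,z(ab),\\
\label{g3}\Av_x \tr(xa)\tr(x^{-1}b)&=[\Gamma]^{-1}\tr(ab).
\end{align}
If $e\in\cM(\Gamma)$ is an idempotent, then
\begin{align}\label{g4}
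e\kappa=\Av_{x,y}\,(exe)(eye)(ex^{-1}e)(ey^{-1}e).
\end{align}
\end{lem}
\begin{proof}
The left side of (\ref{g1}) is $z(z(a)b)$, and (\ref{g3}) is clear for
points $a,b$. For points $a,b$, the substitution $x\mapsto xa^{-1}$
turns the left side of (\ref{g2}) into
$$\Av_x z(x)z(x^{-1}ba)=z\Bigl(\Av_x z(x)x^{-1}\,ba\Bigr)
=\kappa\,z(ab).$$
For points $a_1,a_2,a_3$, make the substitutions $x\mapsto xa_1^{-1}$,
$y\mapsto y(a_2a_1)^{-1}$ and $x\mapsto a_3a_2a_1x$ in this order.
They give
$$\Av_{x,y}\,xa_1ya_2x^{-1}a_3y^{-1}=a_3a_2a_1\kappa.$$
Hence this holds for all $a_i\in\cM(\Gamma)$. Taking $a_i=e$ and
multiplying by $e$ on both sides, we get (\ref{g4}).
\end{proof}

\subsection{Parabolic inflation}
For a unipotent subgroup $N\subset\Gamma$ put $e_N=\Av_{u\in N}u$.
This is an idempotent which absorbs the points of $N$ and commutes
with the points of its normalizer. If $R\subset\Gamma$ is a parabolic
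subgroup with unipotent radical $U_R$ and Levi quotient $L_R$, we
abbreviate $e_{U_R}$ to $e_R$ and define the \textit{inflation}
$$\iota_R\colon\cM(L_R)\longrightarrow\cM(\Gamma),\qquad
\iota_R(l)=\tilde l\,e_R,$$
where $\tilde l\in R$ is any lift of the point $l$. The map $\iota_R$
is multiplicative and $\iota_R(1)=e_R$. For the stabilizer $P_F$ of a
flag $F$ in a vector space $V$, we write $U_F$, $L_F$, $e_F$,
$\iota_F$. In particular a subspace $W\subset V$ gives
$$L_W=\GL(W)\times\GL(V/W),\qquad U_W=1+\Hom(V/W,W).$$
If $W$ is a member of $F$, then $\iota_F$ is the composition of
$\iota_W$ with the inflations for the flags induced on $W$ and $V/W$.

The following is a version of Mackey's formula.
\begin{lem}\label{mackey}
Let $R,R'\subset\Gamma$ be parabolic subgroups, and let $v$ run over
constants representing $R\backslash\Gamma/R'$. There are
$c_v\in\Lambda$ such that
\begin{multline*}
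\Av_{x\in\Gamma}\,e_Rxe_{R'}\otimes e_{R'}x^{-1}e_R\\
=\sum_vc_v\Av_{m\in L_R,\ m'\in L_{R'}}
\iota_R(m)\,v\,\iota_{R'}(m')\otimes
\iota_{R'}(m'^{-1})\,v^{-1}\iota_R(m^{-1}).
\end{multline*}
\end{lem}
\begin{proof}
Apply (\ref{orbit}) to the finitely many orbits of $R\times R'$ on
$\Gamma$. The stabilizers $R\cap vR'v^{-1}$ are unit groups of
algebras, and $c_v=[RvR']/[\Gamma]$.
\end{proof}

For two subspaces $W,W'\subset V$, choose a decomposition
$V=\bigoplus_{a,b\in\{0,1\}}V_{ab}$ with $W=V_{11}\oplus V_{10}$ and
$W'=V_{11}\oplus V_{01}$. The subspace $W'$ induces subspaces of $W$
and $V/W$, and so a parabolic subgroup $R\subset L_W$. Likewise $W$
induces $R'\subset L_{W'}$. Both have the Levi quotient
$M=\prod\GL(V_{ab})$.

\begin{lem}\label{two}
For a point $m\in M$ we have
$$\iota_W(\iota_R(m))\,e_{W'}=m\,e_We_{W'}
=e_W\,\iota_{W'}(\iota_{R'}(m)).$$
\end{lem}
\begin{proof}
The group $U_R$ lifts to
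$N=1+\Hom(V_{10},V_{11})+\Hom(V_{00},V_{01})$, which is contained in
$U_{W'}$. Thus $\iota_W(\iota_R(m))=m\,e_We_N$ and
$e_Ne_{W'}=e_{W'}$. The second equality is symmetric, because $m$
commutes with $e_W$ and $e_{W'}$.
\end{proof}

\subsection{The modules $\cT_n$}
The \textit{size} of $\Gamma=\GL(V_1)\times\dots\times\GL(V_r)$ is the
maximum of the numbers $\dim V_i$. The trivial group $1$ has size $0$.

\begin{defi}\label{admissible}
For $n\ge0$, let $\cT_n(\Gamma)\subset\cM(\Gamma)$, with $\Gamma$ of
size at most $n$, be the smallest family of $\Lambda$-submodules with
the following properties.
\begin{itemize}
\item It contains $1\in\cM(1)$. For $\dim V\le n$, it contains the
constants of $\GL(V)$ and the element
$\Av_{x}x\otimes x^{-1}\in\cM(\GL(V)\times\GL(V))$.
\item It is stable under external products, permutations of factors,
and isomorphisms of the spaces $V_i$.
\item It is stable under applying one of the following maps to some of
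the factors: the multiplication $\GL(V)\times\GL(V)\to\GL(V)$, the map
$\tr$, and the inflation $\iota_W$ for $0\ne W\subsetneq V$ with
$\dim V\le n$.
\end{itemize}
\end{defi}

Note that $\cT_0(1)=\Lambda$. The module $\cT_n(\GL_n)$ is a ring
which is stable under $z$ and contains $\kappa$ and all $e_F$.

\section{Surfaces with a parabolic boundary}\label{open}
In this section and the next one we fix $n\ge1$ and put $V=\bC^n$,
$G=\GL(V)$. The subspaces $W,W_j$ of $V$ are non-zero and proper, so
that $L_W$ has size less than $n$.

Let $\Gamma,\Gamma'$ have size less than $n$. An element of
$\cM(\Gamma\times\Gamma')$ can be read as a map
$l\mapsto T(l)\in\cM(\Gamma')$ on the points of $\Gamma$, and it
extends to $\cM(\Gamma)$ by integration. We call $T$
\textit{admissible} if
$$(\id\otimes T)\bigl(\cT_{n-1}(\Gamma_0\times\Gamma)\bigr)\subset
\cT_{n-1}(\Gamma_0\times\Gamma')$$
for all $\Gamma_0$ of size less than $n$. For $\Gamma'=1$ we speak of
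an \textit{admissible function}. The operations of
Definition~\ref{admissible} in size less than $n$ are admissible, and
so is the external product with an element of $\cT_{n-1}$.
Compositions, external products and $\Lambda$-linear combinations of
admissible maps are admissible.

\subsection{Decomposition into surfaces}
A \textit{word} is a product in $\cM(G)$ of constants and of letters
$\iota_{W_j}(l_j)$, where the $l_j\in L_{W_j}$ are distinct variables.
It is \textit{parabolic} if it has at least one such letter. A
\textit{surface function} is a function of the form
\begin{align}\label{surf}
\tr\bigl(\kappa^g\,z(w_1)\cdots z(w_r)\bigr),\qquad g,r\ge0,
\end{align}
where the $w_i$ are words in disjoint sets of variables. One may think
of a surface of genus $g$ whose boundary circles are labelled by the
$w_i$.

\begin{lem}\label{normal}
Suppose that all surface functions are admissible. Then
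$\cT_n(\Gamma)=\cT_{n-1}(\Gamma)$ for every $\Gamma$ of size less than
$n$.
\end{lem}
\begin{proof}
Consider the elements of $\cM(\Gamma\times G^m)$ of the form
\begin{align}\label{shape}
\int_{\gamma,l}\mu(\gamma,l)\Av_{x_1,\dots,x_p\in G}
\tr(w'_1)\cdots\tr(w'_r)\;\gamma\otimes w_1\otimes\dots\otimes w_m.
\end{align}
Here $\mu\in\cT_{n-1}(\Gamma\times\prod_jL_{W_j})$, and the $w_i$,
$w_i'$ are products of constants and letters $\iota_{W_j}(l_j)$, $x_s$,
$x_s^{-1}$, each letter occurring exactly once in total. The
$\Lambda$-spans of these elements have the properties listed in
Definition~\ref{admissible}. Indeed an operation within size less than
$n$ changes only $\mu$, and an inflation to $G$ turns two factors of
$\Gamma$ into a new $L_{W_j}$. A factor $G$ can only be conjugated by
a constant, multiplied with another one, or traced. Hence
$\cT_n(\Gamma)$ is contained in the span of the elements (\ref{shape})
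with $m=0$.

It remains to see that $\Av_{x_1,\dots,x_p}\prod_i\tr(w_i')$ is a
product of surface functions in disjoint variables, times an element
of $\Lambda$. Since $\tr(w)=\tr z(w)$, the integrand is a product of
expressions (\ref{surf}) in which the letters $x_s^{\pm1}$ are also
allowed. This form is preserved when we average over one $x_s$. If
$x_s$ and $x_s^{-1}$ occur in the same $z(\,\cdot\,)$, use (\ref{g1}).
If they occur in different ones inside the same trace, use (\ref{g2}).
If they occur in different traces, use (\ref{g3}) and the equality
$\tr(c\,z(a))=\tr(ca)$ for conjugation invariant $c$.
\end{proof}

\subsection{Three subspaces}
The following proposition shortens a word by one letter.

\begin{prop}\label{three}
Let $W_0,W_1,W_2\subset V$, and write $e_i$, $\iota_i$, $P_i$, $U_i$,
$L_i$ for the objects attached to $W_i$. There are finitely many
constants $h_j\in G$ and admissible maps $T_j$ from $L_1$ to
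$L_0\times L_2$ such that, for $l\in L_1$,
\begin{align}\label{tri}
e_0\,\iota_1(l)\,e_2=\sum_j\int_{l_0,l_2}T_j(l)(l_0,l_2)\;
\iota_0(l_0)\,h_j\,\iota_2(l_2).
\end{align}
\end{prop}
\begin{proof}
We first treat a constant $l$, and then a variable one.

\medskip\noindent{\bf Step 1.}
\textit{For a constant $p\in P_1$, the element $e_0e_1pe_2$ is a finite
sum of terms $\int\mu(l_0,l_2)\,\iota_0(l_0)h\iota_2(l_2)$, with
$\mu\in\cT_{n-1}(L_0\times L_2)$ and $h$ constant.}

Put $A=W_1$, and choose a complement $B$ such that $W_0$ is the sum of
its intersections with $A$ and $B$. Multiplying $p$ on the left by a
constant of $U_1$ does not change $e_1p$, and $U_1$ is transitive on
the complements of $A$. So we may assume that $pW_2$ is also the sum
of its intersections with $A$ and $B$. Conjugation by $p$ identifies
$\iota_{W_2}$ with $\iota_{pW_2}$. Thus we can replace $W_2$ by $pW_2$
and assume $p=1$.

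Choose decompositions $A=\bigoplus A_{ab}$ and $B=\bigoplus B_{ab}$,
with $a,b\in\{0,1\}$, such that $W_0$ is the sum of the pieces with
$a=1$ and $W_2$ is the sum of those with $b=1$. A star will denote the
sum over an index. Let $F_0$ and $F_2$ be the flags in $V$ formed by
the partial sums of the following sequences:
\begin{align*}
F_0&:\quad A_{1\ast},\ B_{11},\ B_{10},\ A_{01},\ A_{00},\ B_{0\ast},\\
F_2&:\quad A_{\ast1},\ B_{11},\ B_{01},\ A_{10},\ A_{00},\ B_{\ast0}.
\end{align*}
The third member of $F_i$ is $W_i$. Every point of $U_{F_0}$ is a
product of points of its three subgroups
$$U_0,\qquad U_1\cap P_0,\qquad
N=1+\Hom(B_{10},B_{11})+\Hom(A_{00},A_{01}).$$
Each of them fixes $e_0e_1e_2$ under left multiplication. For $U_0$
this is clear. The second group commutes with $e_0$ and is absorbed by
$e_1$. The third lies in $P_0\cap P_1\cap U_2$, so it commutes with
$e_0e_1$ and is absorbed by $e_2$. By symmetry $U_{F_2}$ fixes
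$e_0e_1e_2$ under right multiplication. Therefore
$$e_0e_1e_2=e_{F_0}\,e_1\,e_{F_2}.$$

Consider the blocks of the commutative group $U_1=1+\Hom(B,A)$. Those
outside $P_0$ form $\Hom(B_{1\ast},A_{0\ast})$, and those outside
$P_2$ form $\Hom(B_{\ast1},A_{\ast0})$. Hence every block other than
$\Hom(B_{11},A_{00})$ is absorbed by $e_{F_0}$ or by $e_{F_2}$, and
$$e_0e_1e_2=\Av_{y\in\Hom(B_{11},A_{00})}e_{F_0}\,(1+y)\,e_{F_2}.$$
Let $H=\GL(B_{11})\times\GL(A_{00})\subset G$ act trivially on the
other pieces, and choose a constant $y_r$ of each possible rank $r$.
By (\ref{orbit}) there are $c_r\in\Lambda$ with
$$e_0e_1e_2=\sum_rc_r\Av_{x\in H}\,
(e_{F_0}x)\,(1+y_r)\,(x^{-1}e_{F_2}).$$
The spaces $B_{11}$ and $A_{00}$ are graded pieces of both flags. For
$x=(x_B,x_A)$ we thus have
$$e_{F_0}x=\iota_{F_0}(1,x_B,1,1,x_A,1),\qquad
x^{-1}e_{F_2}=\iota_{F_2}(1,x_B^{-1},1,1,x_A^{-1},1).$$
Now $\Av_{x\in H}x\otimes x^{-1}$ lies in $\cT_{n-1}(H\times H)$, and
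$\iota_{F_i}$ is the composition of $\iota_i$ with inflations of size
less than $n$. This proves the claim.

\medskip\noindent{\bf Step 2.} \textit{The formula (\ref{tri}) holds.}

Let $R,R'\subset L_1$ be the parabolic subgroups induced by $W_0$ and
$W_2$ respectively. Lemma~\ref{two} with $m=1$ gives
$$e_0\,\iota_1(l)\,e_2=e_0\,\iota_1(e_Rle_{R'})\,e_2.$$
By (\ref{inversion}) and Lemma~\ref{mackey} for $\Gamma=L_1$, we have
\begin{align*}
e_Rle_{R'}&=[L_1]\Av_{x\in L_1}\tr(e_{R'}x^{-1}e_Rl)\;e_Rxe_{R'}\\
&=\sum_v\int_{m,m'}S_v(l)(m,m')\;\iota_R(m)\,v\,\iota_{R'}(m'),
\end{align*}
where
$$S_v(l)=[L_1]\,c_v\Av_{m,m'}
\tr\bigl(\iota_{R'}(m'^{-1})\,v^{-1}\iota_R(m^{-1})\,l\bigr)\;
m\otimes m'.$$
The map $S_v$ is admissible, since it is built from the operations of
Definition~\ref{admissible} in size less than $n$. Let $p\in P_1$ be a
constant lifting $v$, and let $R_0\subset L_0$, $R_2\subset L_2$ be
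the parabolic subgroups induced by $W_1$. Lemma~\ref{two} shows that
$$e_0\,\iota_1\bigl(\iota_R(m)\,v\,\iota_{R'}(m')\bigr)\,e_2
=\iota_0(\iota_{R_0}(m))\cdot e_0e_1pe_2\cdot
\iota_2(\iota_{R_2}(m')).$$
We expand the middle factor by Step 1. Since $\iota_0$ and $\iota_2$
are multiplicative, the result has the form (\ref{tri}).
\end{proof}

\begin{cor}\label{disc}
For every word $w$, the function $\tr(w)$ is admissible.
\end{cor}
\begin{proof}
A constant $h$ can be moved to the right past $\iota_W(l)$, at the
cost of replacing $W$ by $hW$ and transporting $l$ to $L_{hW}$. So we
may assume $w=\iota_{W_1}(l_1)\cdots\iota_{W_s}(l_s)\,h$. We use
induction on $s$. For $s=0$ the trace is $0$ or $1$. For $s=1$ it
vanishes unless $h\in P_{W_1}$, and then it is
$[U_{W_1}]^{-1}\tr(l_1\bar h)$, where $\bar h$ is the image of $h$ in
$L_{W_1}$.

Let $s\ge2$. We have $\tr(w)=\tr(we_{W_1})$ and $he_{W_1}=e_{hW_1}h$.
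So the last letter may be replaced by
$e_{W_{s-1}}\iota_{W_s}(l_s)e_{hW_1}$. Proposition~\ref{three}
replaces this in turn by terms
$\iota_{W_{s-1}}(l')h_j\iota_{hW_1}(l'')$, through admissible maps.
The first new letter merges with $\iota_{W_{s-1}}(l_{s-1})$. The
second, moved past $h$ and around the trace, merges with
$\iota_{W_1}(l_1)$. This leaves words with $s-1$ letters.
\end{proof}

\subsection{Conjugacy classes}
Let $\cJ\subset\cM(G)$ be the $\Lambda$-span of the elements
$z(\iota_W(\mu))$, for all $W$ and all $\mu\in\cT_{n-1}(L_W)$.

\begin{lem}\label{class}
If $h\in G$ is a constant with eigenvalue $t$, then
$z(h)\in\Lambda\cdot t+\cJ$. Here $t$ is regarded as a scalar matrix.
\end{lem}
\begin{proof}
We use descending induction on $\dim\ker(h-t)$. If $h=t$ there is
nothing to prove. Otherwise put $W=\ker(h-t)$, and let
$l=(t,\bar h)\in L_W$ be the image of $h$. After choosing a complement
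of $W$ we have
$$z(\iota_W(l))=\Av_{y\in\Hom(V/W,W)}z(h_y),\qquad
h_y=\begin{pmatrix}t&y\\0&\bar h\end{pmatrix}.$$
Put $D_j=\ker(\bar h-t)\cap\im(\bar h-t)^{j-1}$ for $j\ge1$. Then
\begin{align}\label{jordan}
\dim\ker(h_y-t)^j=\dim W+\dim\ker(\bar h-t)^{j-1}
+\dim(\ker y\cap D_j).
\end{align}
Let $R\subset\GL(D_1)$ be the stabilizer of the flag $D_\bullet$. The
group $\GL(W)\times R$ has finitely many orbits on $\Hom(D_1,W)$,
distinguished by the numbers $\dim(\ker y\cap D_j)$, and the
stabilizers are unit groups of algebras. The preimages of these orbits
stratify $\Hom(V/W,W)$, and their classes are units of $\Lambda$.

By (\ref{jordan}) the Jordan form of $h_y$ is constant on each
stratum. Matrices over a field $K$ with the same Jordan form are
conjugate over $K$, so $z(h_y)$ is constant on each stratum. The
matrix $h$ lies in the stratum where $y|_{D_1}$ is injective, and on
the other strata $\dim\ker(h_y-t)>\dim W$. Solving for $z(h)$ and
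applying the induction hypothesis, we obtain the result.
\end{proof}

\subsection{Surfaces of arbitrary genus}
\begin{prop}\label{boundary}
The surface function (\ref{surf}) is admissible if $w_1$ is parabolic.
\end{prop}
\begin{proof}
Apply Lemma~\ref{class} to those $w_i$ which are not parabolic, and
absorb the scalar matrices into $w_1$. This reduces us to the case
where all $w_i$ are parabolic. After a cyclic permutation, $w_i$
begins with a letter attached to some subspace $W_i$. With
$e_i=e_{W_i}$ we then have $w_i=e_iw_i$ and $z(w_i)=z(e_iw_ie_i)$. Put
$e=e_1$. Since $\kappa$ and the $z(w_i)$ are central, (\ref{surf})
equals
$$\tr\Bigl((e\kappa)^g\,w_1\prod_{i\ge2}e\,z(w_i)\,e\Bigr),
\qquad
e\,z(w_i)\,e=\Av_x\,(exe_i)\,w_i\,(e_ix^{-1}e).$$
Expand each factor $e\kappa$ by (\ref{g4}). Every variable $x\in G$
now occurs in a pair $e_Wxe_{W'}$, $e_{W'}x^{-1}e_W$. By
Lemma~\ref{mackey} we can replace it by a constant and by pairs
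$(m,m^{-1})$, $(m',m'^{-1})$ averaged over $L_W$ and $L_{W'}$. These
averages belong to $\cT_{n-1}$, and what is being averaged is the
trace of a word. Hence Corollary~\ref{disc} applies.
\end{proof}

\section{Closed surfaces}\label{closed}
We keep the notation of Section~\ref{open}. The remaining surface
functions are $\tr(\kappa^gt)$ for scalar matrices $t$. Exponentials
are needed only here.

\subsection{The Gelfand--Graev idempotent}
Let $U\subset\GL_n$ be the group of upper unitriangular matrices, and
let $\chi\colon U\to\bA^1$ be the homomorphism
$\chi(u)=\sum_iu_{i,i+1}$. Define
$$\varepsilon_n=\Av_{u\in U}\psi(\chi(u))\,u,\qquad
\gamma_n=z(\varepsilon_n).$$
Write $\varepsilon=\varepsilon_n$. For a point $u\in U$ we have
$u\varepsilon=\varepsilon u=\psi(-\chi(u))\varepsilon$, so
$\varepsilon$ is an idempotent. The proof of the next lemma is that of
Gelfand and Graev~\cite{GG}, and we include it to show that it
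is valid for motivic functions.

\begin{lem}\label{commute}
For a field $K\supset\bC$ and $x,y\in G(K)$, the elements
$\varepsilon x\varepsilon$ and $\varepsilon y\varepsilon$ of
$\cM(G_K)$ commute.
\end{lem}
\begin{proof}
Let $\theta$ be the reflection of matrices in the antidiagonal. It is
an anti-involution of $G$ preserving $U$ and $\chi$, so
$\theta(\varepsilon)=\varepsilon$. We claim that $\theta$ fixes
$\varepsilon x\varepsilon$ for every point $x$. By the Bruhat
decomposition over $K$ we may assume that $x$ is monomial, say
$xv_i=a_iv_{w(i)}$ for the standard basis $v_i$.

Suppose $w(i)<w(i+1)$, and let $u_s=1+sE_{i,i+1}$. Then
$xu_sx^{-1}\in U$, and $\chi(xu_sx^{-1})-\chi(u_s)=cs$ for some
$c\in K$. Computing $\varepsilon xu_s\varepsilon$ in two ways gives
$\varepsilon x\varepsilon=\psi(cs)\,\varepsilon x\varepsilon$. If
$c\ne0$, integration over $s\in\bA^1$ shows that
$\varepsilon x\varepsilon=0$.

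So we may assume $c=0$ for all such $i$. This means that
$w(i)<w(i+1)$ implies $w(i+1)=w(i)+1$ and $a_i=a_{i+1}$. Then $x$ is
block antidiagonal and its blocks are scalar matrices, hence
$\theta(x)=x$. This proves the claim.

The product $\varepsilon x\varepsilon\cdot\varepsilon y\varepsilon
=\Av_u\psi(\chi(u))\,\varepsilon xuy\varepsilon$ is therefore fixed by
$\theta$ as well. Since $\theta$ reverses products, the lemma follows.
\end{proof}

\begin{prop}\label{handle}
We have $\gamma_n\kappa=\gamma_n^3$ in $\cM(G)$.
\end{prop}
\begin{proof}
By (\ref{g4}) and Lemma~\ref{commute},
$$\varepsilon\kappa
=\Av_x(\varepsilon x\varepsilon)(\varepsilon x^{-1}\varepsilon)\cdot
\Av_y(\varepsilon y\varepsilon)(\varepsilon y^{-1}\varepsilon)
=(\varepsilon\gamma_n\varepsilon)^2=\varepsilon\gamma_n^2.$$
Now apply $z$.
\end{proof}

\subsection{Expansion of the identity}
Next we create a puncture of type $\gamma_n$ on a closed surface. We
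use Fourier expansion one column at a time, as in the theory of
Whittaker functions~\cite{Sh}. Put
$d_n=\prod_{i=1}^{n-1}(\bL^i-1)$, which is a unit of $\Lambda$.

\begin{lem}\label{fourier}
We have $1-d_n\gamma_n\in\cJ$. In particular
$\gamma_n\in\cT_n(\GL_n)$.
\end{lem}
\begin{proof}
We use induction on $n$, starting from $\gamma_1=1$. For
$1\le m\le n$, let $N_m\subset U$ be the subgroup whose upper left
$m\times m$ block is the identity, and put
$$f_m=\Av_{u\in N_m}\psi\Bigl(\sum_{i\ge m}u_{i,i+1}\Bigr)u.$$
Then $f_n=1$ and $f_1=\varepsilon_n$. Fix $1\le m<n$. Let
$D\cong\bA^m$ be the subgroup of $U$ whose off-diagonal entries lie in
column $m+1$, so that $N_m=D\ltimes N_{m+1}$. For a linear form $\ell$
on $D$ put $e_\ell=\Av_{u\in D}\psi(\ell(u))\,u$. Then
$\int_\ell e_\ell=1$, and so
$$z(f_{m+1})=\int_\ell z(e_\ell f_{m+1}).$$

The upper left subgroup $\GL_m$ commutes with $f_{m+1}$. Over any
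field it is transitive on the non-zero forms $\ell$, and for
$\ell(u)=u_{m,m+1}$ we have $e_\ell f_{m+1}=f_m$. For $\ell=0$ we have
$e_\ell f_{m+1}=\iota_W(1\otimes\varepsilon_{n-m})$, where $W$ is
spanned by $v_1,\dots,v_m$. Inside $z$ we may first average over
conjugation by $\GL(V/W)$. Hence
$$z(f_{m+1})=(\bL^m-1)\,z(f_m)
+z\bigl(\iota_W(1\otimes\gamma_{n-m})\bigr).$$
The last term lies in $\cJ$ by the induction hypothesis. Combining
these equalities for $m=n-1,\dots,1$ proves the lemma.
\end{proof}

\begin{exam}
For $n=2$ the lemma reads $1=(\bL-1)\gamma_2+z(e_W)$, where $W$ is a
line. Over $\mathbb{F}_q$, the elements $\gamma_2$ and $z(e_W)$ act on
an irreducible representation of dimension $q-1$, $q$ or $q+1$ by
$$\Bigl(\frac1{q-1},\,0\Bigr),\qquad\Bigl(\frac1q,\,\frac1q\Bigr),
\qquad\Bigl(\frac1{q+1},\,\frac2{q+1}\Bigr)$$
respectively. Proposition~\ref{handle} corresponds to the fact that
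$\kappa$ acts by the inverse square of the dimension.
\end{exam}

\subsection{The reduction theorem}
\begin{thm}\label{reduction}
If $\Gamma$ has size less than $n$, then
$\cT_n(\Gamma)=\cT_{n-1}(\Gamma)$. In particular $\cT_n(1)=\Lambda$
for all $n$.
\end{thm}
\begin{proof}
By Lemma~\ref{normal} we must show that all surface functions are
admissible. By Proposition~\ref{boundary} and Lemma~\ref{class}, it is
enough to show that $\tr(\kappa^gt)\in\cT_{n-1}(1)$ for a scalar
matrix $t$. Put $f=1-d_n\gamma_n$, which lies in $\cJ$ by
Lemma~\ref{fourier}. Proposition~\ref{handle} gives
$\gamma_n\kappa^g=\gamma_n^{2g+1}$, and hence
$$\kappa^g=f\kappa^g+d_n^{-2g}(1-f)^{2g+1}.$$
So $\tr(\kappa^gt)$ is a $\Lambda$-linear combination of
$\tr(t)\in\{0,1\}$ and of terms $\tr(\kappa^{g'}f^rt)$ with $r\ge1$.
These terms belong to $\cT_{n-1}(1)$ by Proposition~\ref{boundary}.
The last assertion follows from $\cT_0(1)=\Lambda$.
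\end{proof}

\section{Comparison of motivic classes and point counts}\label{compare}
We now express the varieties of the introduction by elements of
$\cT_n(1)$. Since $\KSt\to\cM(\mathrm{pt})$ is injective,
Theorem~\ref{reduction} then shows that their classes lie in
$\Lambda\subset\KSt$.

\begin{lem}\label{poly}
Let $Y$ be a variety with $[Y]\in\Lambda$. Then there is $P\in\bZ[q]$
with $E(Y;u,v)=P(uv)$ and $[Y]=P(\bL)$.
\end{lem}
\begin{proof}
Write $[Y]=P(\bL)$ with $P\in\bZ[q^{\pm1},(q^i-1)^{-1}:i\ge1]$. The
Hodge--Deligne polynomial extends to a ring homomorphism
$\KSt\to\mathbb{Q}(u,v)$, so $E(Y;u,v)=P(uv)$. Setting $v=1$ shows
that $P\in\bZ[q]$.
\end{proof}

\subsection{Surface groups}
\begin{thm}\label{surface}
For the variety $X$ in (\ref{X}), there is $P\in\bZ[q]$ with
$E(X;u,v)=P(uv)$ and $[X]=P(\bL)$ in $\KSt$.
\end{thm}
\begin{proof}
Choose $h_j\in C_j$. Its centralizer is the unit group of an algebra,
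so by (\ref{orbit}) the characteristic function of $C_j$ is
$[C_j]\,z(h_j)$, with $[C_j]\in\Lambda$. Therefore
$$[X]=[G]^{2g}\prod_j[C_j]\cdot
\tr\bigl(\kappa^gz(h_1)\cdots z(h_k)\bigr)\in\cT_n(1).$$
Now apply Theorem~\ref{reduction} and Lemma~\ref{poly}.
\end{proof}

\begin{cor}\label{formula}
The formulas (\ref{count}) hold in $\KSt$, with the numbers of points
replaced by classes and $q$ replaced by $\bL$.
\end{cor}
\begin{proof}
By Katz's theorem~\cite[Appendix]{HRV}, if a variety has a model over
a finitely generated subring of $\bC$ whose point counts are given by
one polynomial $P(q)$, then its Hodge--Deligne polynomial is $P(uv)$.
So (\ref{count}) determines the polynomial in Theorem~\ref{surface}
for $X_{g,n}^1$ and $X_{g,n}^{\zeta}$.
\end{proof}

\begin{cor}\label{coarse}
Let $C_1,\dots,C_k$ be generic semisimple classes in the sense
of~\cite{HLRV}, and suppose that the multiplicities of all their
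eigenvalues have greatest common divisor $1$. Then the class in $\KSt$
of the character variety $M=X/\!\!/\PGL_n$ is its Hodge--Deligne
polynomial, computed in~\cite{HLRV}, evaluated at $uv=\bL$.
\end{cor}
\begin{proof}
By~\cite[Section 2.1]{HLRV}, the map $X\to M$ is a principal
$\PGL_n$-bundle. The determinants of the eigenspace bundles of the
$Y_j$ are $\GL_n$-equivariant line bundles on $X$, and their central
weights are the multiplicities. So some product of their powers has
weight $1$. The complement of its zero section is a principal
$\GL_n$-bundle on $M$ which lifts $X$. Hence $X\to M$ is Zariski
locally trivial, and $[M]=(\bL-1)[X]/[\GL_n]\in\Lambda$. Now apply
Lemma~\ref{poly}.
\end{proof}

\begin{rmk}
In the proof of Theorem~\ref{surface} one can replace $z(h_j)$ by
$z(h_je_{F_1}\cdots e_{F_s})$ for arbitrary flags $F_i$. Thus the
theorem also holds when the datum $Y_j$ is replaced by a tuple
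$(x,u_1,\dots,u_s)\in G\times\prod_iU_{F_i}$ with monodromy
$xh_ju_1\cdots u_sx^{-1}$. For alternating opposite flags, these are
the Stokes data with fixed formal monodromy at an untwisted irregular
singularity with one level~\cite{Bo}.
\end{rmk}

\subsection{Multiplicative preprojective algebras}
Take a finite quiver, in which loops are allowed. At each vertex $i$
fix a vector space $V_i$ and a scalar $t_i\in\bC^{\ast}$. A
representation of the multiplicative preprojective algebra~\cite{CBS}
assigns to each arrow $\alpha\colon j\to i$ linear maps
$a_\alpha\colon V_j\to V_i$ and $b_\alpha\colon V_i\to V_j$, such that
$1+a_\alpha b_\alpha$ is invertible and
\begin{align}\label{mpa}
\prod_{\alpha\text{ into }i}(1+a_\alpha b_\alpha)
\prod_{\alpha\text{ out of }i}(1+b_\alpha a_\alpha)^{-1}=t_i
\end{align}
for all $i$. The factors are taken in any fixed order. Let $Z$ be the
variety of these representations.

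\begin{thm}\label{quiver}
There is $P\in\bZ[q]$ with $E(Z;u,v)=P(uv)$ and $[Z]=P(\bL)$ in $\KSt$.
\end{thm}
\begin{proof}
For vector spaces $A,B$ put $L=\GL(A)\times\GL(B)$ and
$$\nu=\int_{a,b}(1+ab)\otimes(1+ba)^{-1}\in\cM(L),$$
where $a\colon B\to A$ and $b\colon A\to B$ run over the pairs with
$1+ab$ invertible. The class $[Z]$ is obtained from the external
product of one such element for each arrow, by multiplying factors as
in (\ref{mpa}), multiplying by $t_i^{-1}$, and applying $\tr$. So it
suffices to show that $\nu\in\cT_N(L)$ for $N\ge\dim A+\dim B$. This
is clear if $A$ or $B$ is zero.

Otherwise we use the description of such pairs as Stokes data, which
appears in~\cite{Bo}. Consider the following equation in
$\GL(A\oplus B)$:
$$\begin{pmatrix}1&0\\b&1\end{pmatrix}
\begin{pmatrix}1&a\\0&1\end{pmatrix}
=\begin{pmatrix}1&a'\\0&1\end{pmatrix}
\begin{pmatrix}l_1&0\\0&l_2\end{pmatrix}
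\begin{pmatrix}1&0\\b'&1\end{pmatrix}.$$
It has a solution $(a',b',l_1,l_2)$ exactly when $1+ba$ is invertible.
The solution is unique and depends regularly on $(a,b)$, with
$l_1=(1+ab)^{-1}$ and $l_2=1+ba$. Regarding $A$ and $B$ as subspaces
of $A\oplus B$, we obtain
$$\nu=\bL^{4\dim A\dim B}\,[L]\,\Av_{l\in L}
\tr\bigl(e_Ae_B\,\iota_A(l)\,e_B\bigr)\;l^{-1},$$
which lies in $\cT_N(L)$. We conclude by Theorem~\ref{reduction} and
Lemma~\ref{poly}.
\end{proof}

\begin{rmk}
Our proof divides by $\bL$ and by $\bL^i-1$, and we make no claim in
the ring $\KVar$ itself. Also Corollary~\ref{formula} concerns
representation varieties and character stacks. For primitive $\zeta$,
the $\PGL_n$-bundle $X_{g,n}^{\zeta}\to X_{g,n}^{\zeta}/\!\!/\PGL_n$
need not be Zariski locally trivial, and we do not determine the class
of its base.
\end{rmk}

\end{document}
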